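# Isomorphic Rigidity for Non-commutative $L_1$-Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a II$_1$ factor with separable predual and let $N$ be a semifinite von Neumann algebra. We prove that if the Banach space $M_*$ is isomorphic to a subspace of $N_*$, then $M$ or its opposite embeds, as a von Neumann algebra, in a corner of finite trace of $N\bar\otimes B(\ell_2)$. We assume neither complete boundedness, nor complementation, nor small distortion. This gives an algebraic criterion for the preduals of two II$_\infty$ factors, or of two McDuff factors, to be isomorphic. It also shows that some II$_\infty$ factors are determined, up to isomorphism or anti-isomorphism, by the isomorphism class of their predual, and that there is a continuum of countable groups whose Fourier algebras are pairwise incomparable as Banach spaces.

## Introduction

Grothendieck's theorem [G] (GT in short) extracts algebraic information from a norm estimate. Its non-commutative form is due to Pisier [P1] and Haagerup [H]. For every bounded bilinear form $u$ on a product $A\times B$ of $C^*$-algebras, it provides states such that
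$$|u(a,b)|\le \|u\|\,\{f_1(aa^*)+f_2(a^*a)\}^{1/2}\{g_1(b^*b)+g_2(bb^*)\}^{1/2}.\tag{0.1}$$
Pisier and Shlyakhtenko [PS] found the operator space counterpart of (0.1). Haagerup and Musat [HM1] completed it, and the matrix valued version left open in [PS] was disproved in [AJP].

As noted in [PS], (0.1) splits $u$ into two pieces, one jointly completely bounded on $A\times B$ and the other on $A\times B^{op}$. So, for maps from a $C^*$-algebra to a non-commutative $L_1$-space, passing to the opposite algebra accounts for the whole difference between bounded and completely bounded maps. One application in [PS] concerns the operator spaces which embed, together with their duals, in non-commutative $L_1$-spaces. Those spaces are Hilbertian. Here we consider the other extreme: subspaces which are themselves non-commutative $L_1$-spaces.

Isometries between von Neumann algebras, or between their preduals, come from Jordan homomorphisms ([Kad], [Y]). The isomorphic question is the following.

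**Problem 0.1.** *When is $M_*$ isomorphic, as a Banach space, to $N_*$ or to a subspace of $N_*$?*

Haagerup, Rosenthal and Sukochev [HRS] classified the preduals of semifinite hyperfinite algebras up to isomorphism. Beyond that case, some preduals can be told apart by means of injectivity or of approximation properties (see [HP], [CS], [P2], [HX]). The general results known to us require completely bounded maps and a further hypothesis. Haagerup and Musat [HM2] showed that the preduals of two properly infinite *hyperfinite* algebras are completely isomorphic iff each algebra embeds in the other with a normal expectation. Ricard and Roydor [RR] showed that two von Neumann algebras at *sufficiently small* completely bounded distance are isomorphic.

We write $M\hookrightarrow_s N$ if there is a non-zero normal $*$-homomorphism $\pi\colon M\to N\bar\otimes B(\ell_2)$ such that $\pi(1)$ has finite trace. For II$_1$ factors this means that $M$ is isomorphic to a subfactor of an amplification $N^t$. Our main results are as follows.

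**Theorem 0.2.** *Let $M$ be a II$_1$ factor with separable predual, and let $N$ be a von Neumann algebra with a normal semifinite faithful trace. Let $j\colon L_1(M)\to L_1(N)$ be a bounded linear map such that*
$$\inf\{\|j(u)\|_1 : u\in M\text{ unitary}\}>0.$$
*Then $M\hookrightarrow_s N$ or $M^{op}\hookrightarrow_s N$.*

**Corollary 0.3.** *For $M,N$ as above, the following are equivalent.*

(i) *$M_*$ is isomorphic to a subspace of $(N\bar\otimes B(\ell_2))_*$.*

(ii) *$M_*$ is isometric to a contractively complemented subspace of $(N\bar\otimes B(\ell_2))_*$.*

(iii) *$M\hookrightarrow_s N$ or $M^{op}\hookrightarrow_s N$.*

Recall that $M$ is McDuff if $M\cong M\bar\otimes R$, where $R$ is the hyperfinite II$_1$ factor.

**Corollary 0.4.** *For II$_1$ factors $M,N$ with separable preduals, the following are equivalent.*

(i) *The Banach spaces $(M\bar\otimes B(\ell_2))_*$ and $(N\bar\otimes B(\ell_2))_*$ are isomorphic.*

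(ii) *Each of these spaces is isomorphic to a subspace of the other.*

(iii) *$M\hookrightarrow_s P\hookrightarrow_s M$, where $P=N$ or $P=N^{op}$.*

*These conditions hold whenever $M_*$ and $N_*$ are isomorphic. If $M$ and $N$ are McDuff, the converse is true.*

Thus every non-embedding theorem for II$_1$ factors which is stable under amplifications and opposites becomes a theorem about Banach spaces. Examples are given in §§3 and 4. To our knowledge, it was not previously known that the separable preduals of II$_1$ factors fall into infinitely many isomorphism classes.

The proof looks for an "atomic part" of $j$, as Kalton [Kal] did for operators on the classical $L_1$ (see also [ES]). Two tools are missing here: $j$ has no modulus, and the unitary group of $M$ need not be amenable. We first use GT to obtain an $L_2$-estimate. The Khintchine inequality of order two then shows that $j(uw)$ is correlated with a product $a(u)b(w)$ or $b(w)a(u)$ (Proposition 2.3). This is the main step, and it is where the opposite algebra appears. Applying it on both sides, along a random walk, we obtain a function which is bounded in operator norm and asymptotically linear. A Liouville theorem (Proposition 2.5) turns this function into a representation of $M$, and a convexity argument in the style of [Po2] produces the embedding.

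No novelty is claimed for Lemma 2.4 and Proposition 2.5. As the author recalls it, a Liouville theorem of this kind, proved with free increments and first-letter multipliers, is the main step of the work [OA] on the Kadison–Ringrose conjecture. That reference is quoted from memory, so we give a full proof of the version we need. The random walk is built by the method of [KV]. Harmonic operators for random walks on II$_1$ factors were studied in [DP].

## §1. Background

**1.1.** In §§1 and 2, $M$ and $N$ are as in Theorem 0.2. Both traces are denoted by $\tau$, with $\tau(1)=1$ on $M$. The operator norm is $\|\cdot\|$. The algebras $N$ and $N^{op}$ have the same $L_p$-spaces, and $M\hookrightarrow_sN^{op}$ iff $M^{op}\hookrightarrow_sN$. We put
$$\mathcal D=\{y\in N:\|y\|\le1,\ \|y\|_2\le1\},\qquad |||x|||=\sup_{y\in\mathcal D}|\tau(xy^*)|.$$
Thus $|||x|||\le\min(\|x\|_1,\|x\|_2)$. If the trace of $N$ is a state, then $|||x|||=\|x\|_1$.

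A contraction $j\colon L_1(M)\to L_1(N)$ will be called *admissible* if there is a constant $C$ such that $\|j(x)\|_2\le C\|x\|$ for all $x\in M$.

**1.2.** For separately normal forms, the states in (0.1) can be chosen normal [H]. Hence, for every contraction $j\colon L_1(M)\to L_1(N)$, there is a normal state $\varphi$ on $N$ such that
$$|\tau(j(x)y^*)|\le2\|x\|\,\varphi(y^*y+yy^*)^{1/2}\qquad(x\in M,\ y\in N).\tag{1.1}$$

**1.3.** Let $Y=[Y_{wu}]$ be a finite rectangular matrix over $N$, and let ${}^tY$ be its transpose. We set
$$\|Y\|_r=\Big\|\sum_{w,u}Y_{wu}Y_{wu}^*\Big\|^{1/2},\qquad\|Y\|_c=\Big\|\sum_{w,u}Y_{wu}^*Y_{wu}\Big\|^{1/2},$$
$$[Y]=\max\{\|Y\|,\|{}^tY\|,\|Y\|_r,\|Y\|_c\}.$$
For a matrix $X$ of the same size over $L_1(N)$, let $\langle X,Y\rangle=\sum\tau(X_{wu}Y_{wu}^*)$. The non-commutative Khintchine inequality of order two ([HP], based on [LPP]) says that
$$|\langle X,Y\rangle|\le\kappa\,[Y]\ \mathbb E\Big\|\sum_{w,u}\varepsilon'_w\varepsilon_uX_{wu}\Big\|_1.\tag{1.2}$$
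Here $\kappa$ is a numerical constant and all the $\varepsilon_u,\varepsilon'_w$ are independent random signs.

**1.4.** Let $k\ge2$ and $\zeta=e^{2\pi i/k}$. Since $M$ contains the $k\times k$ matrices unitally, it contains unitaries $U,V$ with
$$U^k=V^k=1,\qquad VUV^*=\zeta U.$$
They generate a finite group $W_k$, which contains $\zeta1$. Let $G$ be a countable group of unitaries of $M$ containing $W_k$.

A *mean* is a state $m$ on $\ell_\infty(G)$. We call it *balanced* if it is invariant under left and right translations by $W_k$. If $F$ is a bounded function from $G$ to a dual Banach space, $\int F\,dm$ denotes its weak-$*$ integral. The order of an iterated integral cannot be changed in general.

A balanced mean is a weak-$*$ limit of balanced finitely supported probabilities, and these form a convex set. Mazur's theorem therefore gives the following.

**(M)** *Given a balanced mean $m$ and countably many bounded functions $F$ from $G$ to Hilbert spaces, there are balanced finitely supported probabilities $\nu_l$ such that $\int F\,d\nu_l\to\int F\,dm$ in norm for each of these $F$.*

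**1.5.** Let $m$ be a mean. For $a\in\ell_\infty(G;N)$ we put $E(a)=\int a\,dm$. Consider the span of the functions $w\mapsto a(w)\xi$, with $a\in\ell_\infty(G;N)$ and $\xi\in L_2(N)$. Let $\mathcal H$ be its separated completion for the seminorm $(\int\|F(w)\|_2^2\,dm(w))^{1/2}$.

Then $\mathcal H$ is a normal right $N$-module. The maps $T_a\colon L_2(N)\to\mathcal H$, $T_a\xi=a\xi$, are module maps, and $T_b^*T_a=E(b^*a)$.

The algebra $\mathcal B$ of module maps on $\mathcal H$ is a corner of some $N\bar\otimes B(\ell_2(I))$. It thus carries a trace $\mathrm{Tr}$, with $\mathrm{Tr}(TT^*)=\tau(T^*T)$ for all module maps $T\colon L_2(N)\to\mathcal H$. Every corner of finite trace of $\mathcal B$ is isomorphic to a corner of finite trace of $N\bar\otimes B(\ell_2)$. Setting $\theta_a=T_aT_a^*$, we have
$$\mathrm{Tr}(\theta_a\theta_b)=\|E(b^*a)\|_2^2,\qquad\|\theta_a\|_2\le\sup_w\|a(w)\|\cdot\sup_w\|a(w)\|_2.\tag{1.3}$$

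**1.6.** Let $M^\omega$ be a tracial ultrapower of $M$. By Popa's theorem [Po1], every subalgebra of $M^\omega$ with separable predual is free from some Haar unitary of $M^\omega$.

We also use two standard facts (see [VDN]). First, if $v$ is a Haar unitary free from an algebra $Q$, and $x,y\in Q$ are unitaries, then $xv^{\pm1}y$ is again a Haar unitary free from $Q$. Second, let $g_1,\dots,g_d$ be free generators. The law of $(2d)^{-1/2}\sum(g_i+g_i^{-1})$ in the free group factor is symmetric, has no atoms, is carried by $[-2,2]$, and tends to the semicircle law as $d\to\infty$.

## §2. Proofs

GT enters through the following change of density.

**Lemma 2.1.** *Under the hypothesis of Theorem 0.2, there are an admissible map $j$ and $c>0$ such that $|||j(u)|||\ge c$ for all unitaries $u\in M$.*

**Proof.** Let $j_0$ be a contraction with $\|j_0(u)\|_1\ge c_0>0$ for all unitaries $u$. Let $\varphi=\tau(\rho\,\cdot)$ be given by (1.1). For $L\ge1$ put $e=1_{[0,L]}(\rho)$ and $e_0=1_{[0,1/L]}(\rho)$. Then $\tau(1-e)\le1/L$ and $\tau(1-e_0)\le L$, and $\varphi(e_0)\to0$ as $L\to\infty$.

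Let $j(x)=ej_0(x)e$. Applying (1.1) to elements $eye$ gives $\|j(x)\|_2\le2\sqrt{2L}\,\|x\|$. So $j$ is admissible.

Given $u$, choose a contraction $y$ with $\tau(j_0(u)y^*)\ge c_0$. Write $y=y_1+y_2+y_3$, where
$$y_1=y-eye,\qquad y_2=e_0ye_0,\qquad y_3=eye-e_0ye_0.$$
We have $\|y_1\|\le2$ and $\|y_1\|_2\le2L^{-1/2}$. Since $\varphi$ is normal, $\varphi(y_1^*y_1+y_1y_1^*)\to0$ as $L\to\infty$, uniformly in $y$. The same holds for $y_2$, because $\varphi(e_0)\to0$. By (1.1), for some $L$ independent of $u$, we get $|\tau(j_0(u)y_3^*)|\ge c_0/2$. Finally $y_3=ey_3e$ and $y_3/(2\sqrt L)\in\mathcal D$. So $c=c_0/(4\sqrt L)$ works. ∎

For an integer $n\ge1$ and a rectangular matrix $Z$ over $N$, we put
$$\Lambda Z=Z-Z(1-Z^*Z)^n,\qquad\Lambda'Z={}^t\Lambda({}^tZ).$$
Thus $\Lambda'$ is the operation $\Lambda$ computed over $N^{op}$. Roughly, $\Lambda$ keeps the large singular values of $Z$. The next lemma says that those of $Z$ and those of ${}^tZ$ can be removed simultaneously.

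**Lemma 2.2.** *If $\|Z\|,\|{}^tZ\|\le1$ and $\|Z\|_r,\|Z\|_c\le n^{-1/2}$, then $[Z-\Lambda Z-\Lambda'Z]\le3n^{-1/2}$.*

**Proof.** First, $\|Z-\Lambda Z\|\le\sup_{0\le t\le1}\sqrt t\,(1-t)^n\le n^{-1/2}$. Next, $(\Lambda Z)(\Lambda Z)^*\le ZZ^*$ and $(\Lambda Z)^*(\Lambda Z)\le Z^*Z$. Summing the diagonal entries gives $\|\Lambda Z\|_r,\|\Lambda Z\|_c\le n^{-1/2}$.

Now write $\Lambda Z=ZSZ$, where $S=q(Z^*Z)Z^*$ and $q(t)=(1-(1-t)^n)/t$. Since $q(t)\le\min(n,1/t)$, we have $\|S\|\le\sqrt n$. Let $A_w$ be the rows and $C_u$ the columns of $Z$, so that $(\Lambda Z)_{wu}=A_wSC_u$. For vectors $\xi_w,\eta_u$ in $L_2(N)$, Cauchy–Schwarz gives
$$\Big|\sum_{w,u}\langle SC_u\xi_w,A_w^*\eta_u\rangle\Big|\le\|S\|\,\|Z\|_c\|Z\|_r\Big(\sum\|\xi_w\|^2\Big)^{1/2}\Big(\sum\|\eta_u\|^2\Big)^{1/2}.$$
Hence $\|{}^t(\Lambda Z)\|\le n^{-1/2}$. The same estimates apply to ${}^tZ$, and the triangle inequality concludes. ∎

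For $c>0$ we put $n(c)=\lceil(6\kappa/c)^2\rceil$ and $c'=2^{-n(c)-3}c$.

**Proposition 2.3.** *Let $G\supset W_k$ be as in 1.4, with $k\ge n(c)$. Let $m_0,m$ be balanced means, and let $j$ be an admissible map such that*
$$\int\Big(\int|||j(uw)|||\,dm(w)\Big)dm_0(u)\ge c.$$
*Then there is a function $b\colon G\to\mathcal D$ such that one of the two admissible maps*
$$\psi(x)=\int b(w)j(xw)\,dm(w),\qquad\psi(x)=\int j(xw)b(w)\,dm(w)$$
*satisfies $\int|||\psi(u)|||\,dm_0(u)\ge c'$. The same statement holds with $uw$ and $xw$ replaced by $wu$ and $wx$.*

**Proof.** For $x\in M$ the integrals are taken in $L_2(N)$, and $\psi$ inherits both norm estimates from $j$. The last assertion is the first one for $M^{op}$.

Let $n=n(c)$. Choose $z\colon G\to\mathcal D$ with
$$\tau(j(g)z(g)^*)=|||j(g)|||,\qquad z(\zeta g)=\zeta z(g).$$
This is possible since $\mathcal D$ is weakly compact in $L_2(N)$. Put $z_u(w)=z(uw)$. For a balanced finitely supported probability $\nu$, define
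$$B_\nu a=\sum_u\nu(u)\,z_u\,E(z_u^*a)\qquad(a\in\ell_\infty(G;N)),$$
with $E$ as in 1.5. This map preserves the unit ball of $\ell_\infty(G;N)$. For $r\ge1$ let
$$I_r(\nu)=\sum_u\nu(u)\int\tau\big(j(uw)\,(B_\nu^rz_u)(w)^*\big)\,dm(w),$$
and let $I'_r(\nu)$ be the same quantity computed over $N^{op}$. We claim that
$$\sum_u\nu(u)\int|||j(uw)|||\,dm(w)\le\frac c2+\sum_{r=1}^n\binom nr\big(|I_r(\nu)|+|I'_r(\nu)|\big).\tag{2.1}$$

*Step 1: proof of (2.1) when $m$ is finitely supported.* Let $\alpha_{wu}=(m(w)\nu(u))^{1/2}$, and consider the matrices
$$X=[\alpha_{wu}\,j(uw)],\qquad Z=[\alpha_{wu}\,z(uw)].$$
The left side of (2.1) is $\langle X,Z\rangle$, and $I_r(\nu)=\langle X,Z(Z^*Z)^r\rangle$. So it suffices to prove that
$$|\langle X,Z-\Lambda Z-\Lambda'Z\rangle|\le3\kappa n^{-1/2}.\tag{2.2}$$

For $i\in\mathbb Z/k\mathbb Z$ put
$$p_i=\frac1k\sum_{l=0}^{k-1}\zeta^{-il}U^l,\qquad z^{(i)}(u,w)=\frac1k\sum_{l=0}^{k-1}\zeta^{-il}z(uU^lw).$$
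The $p_i$ are projections of trace $1/k$ with sum $1$. Let $X_i=[\alpha_{wu}\,j(up_iw)]$ and $Z_i=[\alpha_{wu}\,z^{(i)}(u,w)]$. Then $X=\sum X_i$ and $Z=\sum Z_i$.

Each of the substitutions $u\mapsto uU$ and $w\mapsto Uw$ multiplies the entries of $X_i$ and $Z_i$ by $\zeta^i$. Hence $Z_i^*Z_{i'}=0$ and $Z_iZ_{i'}^*=0$ for $i\ne i'$, and likewise for the transposes. It follows that $\Lambda Z=\sum\Lambda Z_i$ and $\Lambda'Z=\sum\Lambda'Z_i$. The same substitutions show that the cross terms vanish in the pairing, so that
$$\langle X,Z-\Lambda Z-\Lambda'Z\rangle=\sum_i\langle X_i,Z_i-\Lambda Z_i-\Lambda'Z_i\rangle.\tag{2.3}$$

The entries of $Z_i$ have norm at most $\alpha_{wu}$, so $\|Z_i\|,\|{}^tZ_i\|\le1$. By Parseval's identity,
$$\sum_iz^{(i)}(u,w)z^{(i)}(u,w)^*=\frac1k\sum_lz(uU^lw)z(uU^lw)^*\le1.$$
Moreover $z^{(i)}(uV,V^*w)=z^{(i-1)}(u,w)$, by the homogeneity of $z$. Since $\nu$ and $m$ are balanced, the $k$ terms on the left have the same average over $(u,w)$. Therefore $\|Z_i\|_r\le k^{-1/2}\le n^{-1/2}$. The same argument applies to $\|Z_i\|_c$. Thus Lemma 2.2 applies to $Z_i$.

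Finally we use the boundedness of $j$ on $L_1$. With $x=\sum\varepsilon_u\nu(u)^{1/2}u$ and $x'=\sum\varepsilon'_wm(w)^{1/2}w$,
$$\mathbb E\Big\|\sum_{w,u}\varepsilon'_w\varepsilon_u(X_i)_{wu}\Big\|_1=\mathbb E\|j(xp_ix')\|_1\le\mathbb E\|xp_i\|_2\ \mathbb E\|p_ix'\|_2\le\frac1k.$$
By (1.2), each term of (2.3) has modulus at most $3\kappa n^{-1/2}/k$. This proves (2.2).

*Step 2: proof of (2.1) in general.* Let
$$K(u',u)=\int z(u'w)^*j(uw)\,dm(w),\qquad Q(u',u)=\int z(u'w)^*z(uw)\,dm(w).$$
Then $K(u',u)\in L_2(N)$ and $Q(u',u)\in\mathcal D$. The number $I_r(\nu)$ is the average, over independent $u_0,\dots,u_r$ with law $\nu$, of
$$\tau\Big(K(u_1,u_0)\,\big(Q(u_1,u_2)\cdots Q(u_r,u_0)\big)^*\Big).$$
It therefore depends continuously, for $\|\cdot\|_2$, on finitely many $m$-integrals. The same is true of $I_r'(\nu)$. Now (2.1) follows from Step 1 and (M).

*Step 3: passage to $m_0$.* Let $K'$ be $K$ computed over $N^{op}$. Let $\sigma$ be the supremum, over $u'\in G$, of the numbers
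$$\int|||K(u',u)|||\,dm_0(u)\qquad\text{and}\qquad\int|||K'(u',u)|||\,dm_0(u).$$
It suffices to show that $\sigma>c'$, for we can then take $b(w)=z(u'w)^*$ with a suitable $u'$.

Put $\Theta_\nu=\sum\nu(u)\theta_{z_u}$, a contraction in $\mathcal B$. By (1.3) and (M), there are balanced finitely supported probabilities $\nu_l$ such that:

- $\Theta_{\nu_l}$ converges in $L_2(\mathcal B)$, and so does its analogue over $N^{op}$;
- $\int F\,d\nu_l\to\int F\,dm_0$ for $F(u)=\int|||j(uw)|||\,dm(w)$, and also for $F(u)=|||K(u',u)|||$ and $F(u)=|||K'(u',u)|||$, for every $u'\in G$.

Let $a$ be in the unit ball of $\ell_\infty(G;N)$. The function $d=(B_\nu-B_{\nu'})a$ is a finite sum $\sum z_uy_u$ with $y_u\in N\cap L_2(N)$. So it belongs to $\mathcal H$, and $\|d\|^2_{\mathcal H}=\mathrm{Tr}(T_dT_d^*)$. Since $T_d=(\Theta_\nu-\Theta_{\nu'})T_a$, we get $\|d\|_{\mathcal H}\le\|\Theta_\nu-\Theta_{\nu'}\|_2$. On such finite sums, $B_\nu$ acts as the contraction $\Theta_\nu$ of $\mathcal H$. A telescoping sum then gives
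$$\|B_\nu^ra-B_{\nu'}^ra\|_{\mathcal H}\le r\|\Theta_\nu-\Theta_{\nu'}\|_2.$$
Also, since $E(z_{u'}^*a)\in\mathcal D$,
$$\Big|\int\tau\big(j(uw)(B_{\nu'}a)(w)^*\big)\,dm(w)\Big|\le\sum_{u'}\nu'(u')\,|||K(u',u)|||.$$
We use the first estimate with $a=z_u$ and the second with $a=B_{\nu'}^{r-1}z_u$. If $C$ is the admissibility constant of $j$, we obtain
$$|I_r(\nu_l)|\le\sum_{u'}\nu_{l'}(u')\int|||K(u',u)|||\,d\nu_l(u)+Cr\|\Theta_{\nu_l}-\Theta_{\nu_{l'}}\|_2.$$
Letting $l\to\infty$ and then $l'\to\infty$ gives $\limsup_l|I_r(\nu_l)|\le\sigma$. The same holds for $I'_r$. Now (2.1) yields $c\le c/2+2^{n+1}\sigma$, that is, $\sigma\ge2c'$. ∎

We next construct the random walk.

**Lemma 2.4.** *Given $W_k$, there is a symmetric, countably supported probability $\mu$ on the unitary group of $M$, invariant under left and right translations by $W_k$, with the following properties.*

(i) *The group $G=\bigcup_n\operatorname{supp}\mu^{*n}$ is $\|\cdot\|_2$-dense in the unitary group.*

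(ii) *There are integers $n_l\to\infty$ such that, if $w_1,\dots,w_d$ are independent with law $\mu^{*n_l}$, then $\tau(x\,g(w_1,\dots,w_d))\to0$ in probability as $l\to\infty$. This holds for every $d$, every $x\in M$ and every non-trivial reduced word $g$.*

**Proof.** Let $(x_l)_{l\ge1}$ be a dense sequence of unitaries. Let $t_l$ be proportional to $4^{-l^2}$, with $\sum t_l=1$, and let $n_l=4^{l^2+l}$. Then
$$n_lt_l\to\infty,\qquad n_l\sum_{l'>l}t_{l'}\to0.\tag{2.4}$$

We choose unitaries $v_{l,i}\in M$, for $i\le n_l^3$, by induction on $l$. Let $\Sigma_l$ consist of $W_k$, of $x_1,\dots,x_l$, and of the $v_{l',i}$ with $l'<l$. Consider the words of length at most $l\,n_l$ in $\Sigma_l$, the $v_{l,i}$ and their inverses. By 1.6 we can arrange that the trace of each such word is within $1/l$ of the value it would have if the $v_{l,i}$ were free Haar unitaries, free from $M$.

A step with law $\mu$ is drawn as follows. Choose a level $l$ with probability $t_l$. Let $s=x_l$ with probability $1/2$, and otherwise let $s=v_{l,i}$ with $i$ uniform. The step is $\gamma s^{\pm1}\gamma'$, where the sign and $\gamma,\gamma'\in W_k$ are uniform and independent. Then (i) is clear.

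Consider the $dn_l$ steps which make up $w_1,\dots,w_d$. With probability tending to $1$, three things happen: no step has level greater than $l$; each $w_a$ involves some $v_{l,i}$; and no index $i$ is used twice at level $l$. The first two follow from (2.4), and the third fails with probability at most $d^2/n_l$.

On this event, single out one letter $v_{l,i}$ in each $w_a$. By 1.6, in the free model the $w_a$ are free Haar unitaries, free from $M$. So for fixed $g$ and $p$, and for $l$ large, $|\tau(x_p\,g(w))|\le1/l$. Since the $x_p$ span a dense subspace of $L_2(M)$, (ii) follows. ∎

From now on $\mu$ and $G$ are as in Lemma 2.4.

**Proposition 2.5.** *Let $\Phi\colon M\to M$ be linear and bounded, both for $\|\cdot\|$ and for $\|\cdot\|_2$.*

(i) *If $\Phi(x)=\sum_g\mu(g)\Phi(xg)g^*$ for all $x\in G$, then $\Phi(x)=\Phi(1)x$ for all $x\in M$.*

(ii) *If $\Phi(x)=\sum_g\mu(g)g^*\Phi(gx)$ for all $x\in G$, then $\Phi(x)=x\Phi(1)$ for all $x\in M$.*

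**Proof.** Assertion (ii) is (i) applied to $x\mapsto\Phi(x^*)^*$. To prove (i), let $H(g)=\Phi(g)g^*$, and let $S_n=s_1\cdots s_n$ be the random walk with steps of law $\mu$. Then $H(S_n)$ is a bounded martingale in $L_2(M)$. It converges in mean square to some $H_\infty$. If $H_\infty$ is constant, then $H$ is constant on $G$, and we are done by density.

Suppose it is not. Replacing $\Phi$ by $y\Phi$ for a suitable $y\in M$, we may assume that $\operatorname{Re}\tau(H_\infty)$ is not constant.

Up to errors tending to $0$ in mean square, $H(S_n)$ depends only on the first $\lfloor n/2\rfloor$ steps, and $H(S_n^{-1})$ only on the last $\lfloor n/2\rfloor$. So this pair converges in law to two independent copies of $H_\infty$. Put
$$\eta(g)=\tfrac12\operatorname{Re}\tau\big(H(g)+H(g^{-1})\big).$$
There are then $\alpha>\beta$ such that the events $\eta(S_n)>\alpha$ and $\eta(S_n)<\beta$ have probability bounded below for large $n$.

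Fix $d$, and let $\mathbb F$ be the free group on $g_1,\dots,g_{2d}$. Call a non-trivial reduced word *simple* if no generator occurs in it twice, with either sign. Let $w=(w_1,\dots,w_{2d})$ be independent with law $\mu^{*n_l}$. If $g$ is simple, of length $r$ and with first letter $t$, then $(t(w),g(w))$ has the law of $(S_{n_l},S_{rn_l})$. Hence
$$\|H(g(w))-H(t(w))\|_2\to0\quad\text{in probability as }l\to\infty.\tag{2.5}$$

By tightness, there is a compact set $\mathcal C\subset L_2(M)$ such that the following event has probability bounded below for large $l$:
$$H(w_i^{\pm1})\in\mathcal C\ \text{ for all }i,\qquad\eta(w_i)>\alpha\ \text{ for }i\le d,\qquad\eta(w_i)<\beta\ \text{ for }i>d.$$
We can thus choose one sample $w$ in this event for each large $l$, in such a way that (2.5) and the limits in Lemma 2.4 (ii) hold as ordinary limits. Only countably many conditions are involved, since $L_2(M)$ is separable.

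These samples define a trace preserving embedding $L(\mathbb F)\subset M^\omega$. The expectation onto $L(\mathbb F)$ sends each $x\in M$ to $\tau(x)1$. For each letter $t$, compactness shows that $H(t(w))$ converges along $\omega$, for $\|\cdot\|_2$, to some $H_t\in M$. By (2.5), $\Phi^\omega(g)=H_t\,g$ for every simple word $g$ beginning with $t$.

Composing $\Phi^\omega$ with the expectation, we get a map $\Psi$ on $L(\mathbb F)$, with the same two bounds as $\Phi$, such that
$$\Psi(g)=\tau(H_t)\,g\qquad(g\text{ simple, with first letter }t).\tag{2.6}$$
The average of $\operatorname{Re}\tau(H_t)$ is at least $\alpha$ over the letters $g_i^{\pm1}$ with $i\le d$. It is at most $\beta$ over the remaining letters.

Now let
$$a=\operatorname{sign}\sum_{i\le d}(g_i+g_i^{-1}),\qquad b=\operatorname{sign}\sum_{i>d}(g_i+g_i^{-1}).$$
These are free self-adjoint unitaries of trace $0$, so $u=ab$ is a Haar unitary. The squared moduli of the Fourier coefficients of $a$ form a probability on the non-trivial words in $g_1,\dots,g_d$. This probability is uniform on the words of each given length. The length is tight as $d\to\infty$: indeed, by 1.6, one may approximate the sign function by a fixed polynomial in $L_2$ of the semicircle law. The same holds for $b$.

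For $n\ge1$, the corresponding probability for $u^n=abab\cdots$ is the law of a concatenation of $2n$ independent such words. For fixed $n$, this concatenation is simple with probability tending to $1$ as $d\to\infty$. Its first letter is uniform among the $g_i^{\pm1}$ with $i\le d$. For $u^{-n}=baba\cdots$, the first letter is uniform among the remaining ones. Put $c_n=\tau(\Psi(u^n)u^{-n})$. By (2.6) and the $L_2$-bound on $\Psi$,
$$\operatorname{Re}c_n\ge\alpha-o(1),\qquad\operatorname{Re}c_{-n}\le\beta+o(1)\qquad(d\to\infty).$$

Compress $\Psi$ to $W^*(u)=L_\infty(\mathbb T)$ and average over rotations. This shows that the Fourier multiplier $(c_n)$ has norm at most $\|\Phi\|$ on the trigonometric polynomials with the sup norm. Since $|\sum_{n=1}^J(z^n-z^{-n})/n|\le4$ on $\mathbb T$, evaluation at $z=1$ gives
$$\Big|\sum_{n=1}^J\frac{c_n-c_{-n}}n\Big|\le4\|\Phi\|.$$
Letting $d\to\infty$, we find $(\alpha-\beta)\sum_{n\le J}1/n\le4\|\Phi\|$ for every $J$. This is absurd. ∎

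Let $m$ be a weak-$*$ cluster point of $\frac1n\sum_{i=1}^n\mu^{*i}$. It is a balanced mean, and for every bounded $F$,
$$\sum_g\mu(g)\int F(gw)\,dm(w)=\int F\,dm=\sum_g\mu(g)\int F(wg)\,dm(w).\tag{2.7}$$

We call $f\colon G\to N$ *asymptotically linear* if it is bounded for $\|\cdot\|$ and for $\|\cdot\|_2$, and if there are linear contractions $j_v\colon L_1(M)\to L_1(N)$, for $v\in G$, such that
$$\int\|f(vx)-j_v(x)\|_1\,dm(v)=0\qquad(x\in G).\tag{2.8}$$
This notion is the same for $N$ and for $N^{op}$.

**Lemma 2.6.** *Let $j$ be admissible, let $b\colon G\to\mathcal D$, and let $\psi(x)=\int j(xw)b(w)\,dm(w)$. For every $\varepsilon>0$ there is an asymptotically linear $f$ such that $\|f(g)-\psi(g)\|_1\le\varepsilon$ for all $g\in G$.*

**Proof.** Let $C$ be the admissibility constant of $j$. Let $h(g)\in L_1(N)_+$ be the density of the normal part of the positive functional
$$y\mapsto\int\tau\big(y\,j(gw)j(gw)^*\big)\,dm(w).$$
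Then $\tau(h(g))\le C^2$. For $y\in N$ we have $\|y\psi(g)\|_2^2\le\int\|yj(gw)\|_2^2\,dm(w)$. Taking the normal part is a positive linear operation. So this inequality and (2.7) give
$$\psi(g)\psi(g)^*\le h(g),\qquad h(g)=\sum_x\mu^{*n}(x)h(gx)\quad(n\ge1).$$

For $L>0$ put
$$s(g)=h(g)(L+h(g))^{-1},\qquad f(g)=(1-s(g))\psi(g).$$
Then $\|f(g)\|^2\le\|(1-s(g))h(g)(1-s(g))\|\le L$ and $\|f(g)\|_2\le C$. Also $\|s(g)\|_2^2\le\tau(s(g))\le C^2/L$. Hence $\|f(g)-\psi(g)\|_1\le C^2L^{-1/2}$, which is at most $\varepsilon$ for large $L$.

The function $t/(L+t)$ is operator concave. Therefore
$$\delta(v)=s(v)-\sum_x\mu^{*n}(x)s(vx)\ge0.$$
Using (2.7) twice, and $0\le s(v)\le1$, we get
$$\sum_x\mu^{*n}(x)\int\|s(vx)-s(v)\|_2^2\,dm(v)=2\int\tau(s(v)\delta(v))\,dm(v)\le2\int\tau(\delta(v))\,dm(v)=0.$$
So $\int\|s(vx)-s(v)\|_2\,dm(v)=0$ for every $x\in G$. Since $\|\psi(vx)\|_2\le C$, (2.8) holds with $j_v(x)=(1-s(v))\psi(vx)$. ∎

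**Lemma 2.7.** *Let $f$ be asymptotically linear. Suppose that, for some $a\colon G\to\mathcal D$,*
$$\int\Big\|\int a(v)f(vx)\,dm(v)\Big\|_2\,dm(x)>0.\tag{2.9}$$
*Then $M\hookrightarrow_sN$.*

**Proof.** We use the notation of 1.5, and put $f_x(v)=f(vx)$. Fix $y\in N\cap L_1(N)$, let $A=\|y\|\sup_g\|f(g)\|$, and set
$$\beta(x,x')=\int\tau\big(f(vx')^*f(vx)\,y\big)\,dm(v)\qquad(x,x'\in G).$$
By (2.8), either occurrence of $f$ may be replaced by $j_v$. So $\beta$ extends in each variable separately to a linear, respectively antilinear, functional on $L_1(M)$ of norm at most $A$.

Using the second variable, we write $\beta(x,x')=\tau(x'^*\Phi_y(x))$, with $\Phi_y(x)\in M$ and $\|\Phi_y(x)\|\le A$ for $x\in G$. Using the first variable, and the fact that $G$ norms $L_1(M)$, we see that $\Phi_y$ extends to a linear operator on $L_1(M)$ of norm at most $A$. By density, $\|\Phi_y(u)\|\le A$ for all unitaries $u$. Hence $\Phi_y$ is bounded on $M$, and on $L_2(M)$ by interpolation.

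By (2.7), $\sum_g\mu(g)\beta(gx,gx')=\beta(x,x')$. So Proposition 2.5 (ii) gives $\Phi_y(x)=x\Phi_y(1)$. Taking $y=\xi\eta^*$, with $\xi,\eta\in N\cap L_2(N)$, we obtain
$$\langle T_{f_x}\xi,T_{f_{x'}}\eta\rangle=\tau\big(x'^*x\,\Phi_{\xi\eta^*}(1)\big).\tag{2.10}$$

Let $\mathcal K\subset\mathcal H$ be the closed submodule spanned by the ranges of the $T_{f_x}$. By (2.10), the formula $\pi(g)T_{f_x}=T_{f_{gx}}$ defines a unitary representation of $G$ on $\mathcal K$ by module maps.

By (2.10) again, for $\xi'$ in a dense invariant subspace of $\mathcal K$, the function $g\mapsto\langle\pi(g)\xi',\xi'\rangle$ is the restriction of a normal functional on $M$. This functional is positive on the weakly dense $*$-algebra spanned by $G$, hence on $M$. Therefore $\pi$ extends to a normal $*$-representation of $M$ on $\mathcal K$. We view it as a homomorphism into $\mathcal B$.

We have $\theta_{f_{gx}}=\pi(g)\theta_{f_x}\pi(g)^*$. By (1.3) we may form the positive element
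$$\Theta=\int\theta_{f_x}\,dm(x)\in L_2(\mathcal B),$$
which is supported by $\mathcal K$. By (1.3) and (2.9),
$$\mathrm{Tr}(\Theta\,\theta_{a^*})=\int\|E(af_x)\|_2^2\,dm(x)>0,$$
so $\Theta\ne0$. By (2.7), $\Theta=\sum\mu(g)\pi(g)\Theta\pi(g)^*$. The strict convexity of $L_2(\mathcal B)$ then shows that $\Theta$ commutes with $\pi(G)$, hence with $\pi(M)$.

For small $t>0$, the projection $q=1_{[t,\infty)}(\Theta)$ is non-zero and has finite trace. The map $x\mapsto\pi(x)q$ is a normal unital $*$-homomorphism from $M$ to $q\mathcal Bq$. By 1.5, $M\hookrightarrow_sN$. ∎

We now have all the ingredients for the main results.

**Proof of Theorem 0.2.** Let $j$ and $c$ be given by Lemma 2.1. Fix $k\ge\max\{2,n(c),n(c')\}$, and construct $\mu$, $G$ and $m$ for this $k$. The formula
$$\int F\,dm_0=\int\Big(\int F(vx)\,dm(v)\Big)dm(x)$$
defines a balanced mean $m_0$. We apply Proposition 2.3 to $j$, $m_0$ and $m$. The conclusion of the theorem is unchanged if $N$ is replaced by $N^{op}$. So we may assume that we obtain $\psi(x)=\int j(xw)b(w)\,dm(w)$, with
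$$\int\Big(\int|||\psi(vx)|||\,dm(v)\Big)dm(x)\ge c'.$$

We now apply the last assertion of Proposition 2.3 to $\psi$, with both means equal to $m$. Writing $c''=(c')'$, we get $a\colon G\to\mathcal D$ such that
$$\int\Big|\Big|\Big|\int a(v)\,\psi(vx)\,dm(v)\Big|\Big|\Big|\,dm(x)\ge c'',$$
where the product is taken either in $N$ or in $N^{op}$.

Let $f$ be given by Lemma 2.6 with $\varepsilon=c''/2$. Since $|||\cdot|||\le\min(\|\cdot\|_1,\|\cdot\|_2)$, condition (2.9) holds in $N$ or in $N^{op}$. By Lemma 2.7, $M\hookrightarrow_sN$ or $M\hookrightarrow_sN^{op}$. ∎

**Proof of Corollary 0.3.** The implication (ii) ⇒ (i) is trivial. The implication (i) ⇒ (iii) is Theorem 0.2 applied to $\widetilde N=N\bar\otimes B(\ell_2)$.

Assume (iii). Since $L_1(M)=L_1(M^{op})$, we may suppose that $M$ sits unitally in a corner $p\widetilde Np$ of finite trace. The trace of this corner restricts to a multiple of the trace of $M$. So, after rescaling, $L_1(M)$ embeds isometrically in $L_1(\widetilde N)$. Compression by $p$, followed by the conditional expectation onto $M$, is a contractive projection onto the image. ∎

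**Proof of Corollary 0.4.** The implication (i) ⇒ (ii) is trivial. Assume either (ii), or that $M_*$ and $N_*$ are isomorphic. By Theorem 0.2, $M\hookrightarrow_sP$ for some $P\in\{N,N^{op}\}$, and either $P\hookrightarrow_sM$ or $P\hookrightarrow_sM^{op}$. In the latter case $M\hookrightarrow_sM^{op}$. Taking opposites gives $M^{op}\hookrightarrow_sM$, so again $P\hookrightarrow_sM$. This proves (iii).

For the converse we use Pełczyński's decomposition method. It shows that two Banach spaces $X,Y$ are isomorphic if $X$ contains complemented copies of $Y$ and of $\ell_1(X)$, and $Y$ contains complemented copies of $X$ and of $\ell_1(Y)$.

Under (iii), each of $M\bar\otimes B(\ell_2)$ and $P\bar\otimes B(\ell_2)$ embeds in the other with a normal conditional expectation. Each also contains its own countable $\ell_\infty$-sum in this way. This gives (i).

A McDuff factor is isomorphic to all its amplifications, and it contains its own countable $\ell_\infty$-sum. So in that case the same argument applies to $M_*$ and $P_*=N_*$. ∎

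## §3. Some applications

In this section all factors have separable preduals. An embedding of Banach spaces means an isomorphism onto a subspace. By duality, $M_*$ embeds in $N_*$ iff there is a weak-$*$ continuous linear map from $N$ onto $M$.

**Corollary 3.1.** *Let $M,N$ be II$_1$ factors such that $M_*$ embeds in $N_*$.*

(i) *If $N$ is hyperfinite, so is $M$.*

(ii) *If $N$ embeds in $R^\omega$, so does $M$.*

(iii) *The Cowling–Haagerup constant of $M$ is at most that of $N$.*

**Proof.** Each of these properties passes to opposites, to amplifications and to subfactors. For (i), this uses Connes' theorem [C]. Now apply Theorem 0.2. ∎

Every separable commutative $L_1$-space embeds in $L_1[0,1]$. There is no analogue of this for factors.

**Corollary 3.2.** *There is no II$_1$ factor $N$ such that $N_*$ contains an isomorphic copy of the predual of every II$_1$ factor.*

**Proof.** Every $N^t$ embeds unitally in $N^t\bar\otimes R^{1/t}\cong N\bar\otimes R$. So, by Theorem 0.2, every II$_1$ factor would embed in $N\bar\otimes N^{op}\bar\otimes R$. This contradicts Ozawa's theorem [O2] that no II$_1$ factor with separable predual contains all the others. ∎

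For some factors, Kadison's conclusion about isometries survives under an arbitrary isomorphism of the preduals.

**Corollary 3.3.** *There is a II$_1$ factor $M$ with the following properties.*

(i) *Every II$_1$ factor whose predual is isomorphic to $M_*$ is isomorphic or anti-isomorphic to an amplification of $M$.*

(ii) *Every II$_\infty$ factor whose predual is isomorphic to $(M\bar\otimes B(\ell_2))_*$ is isomorphic or anti-isomorphic to $M\bar\otimes B(\ell_2)$.*

**Proof.** Popa and Vaes [PV] construct II$_1$ factors $(M_i)_{i\in\mathbb Z}$ with this property: if $P$ is a II$_1$ factor and $M_i\hookrightarrow_sP\hookrightarrow_sM_l$, then $P\cong M_k^t$ for some $i\le k\le l$ and $t>0$. Take $M=M_0$ and apply Corollary 0.4. ∎

**Remark.** We do not know whether Corollary 0.3 has an analogue for targets of type III, or for $L_p$ with $1<p\ne2<\infty$. The trace is used in Lemma 2.1 and in the compactness arguments of Proposition 2.3. The exponent $p=1$ is used in Proposition 2.5, whose proof rests on the unboundedness of the Hilbert transform on $L_\infty(\mathbb T)$.

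## §4. Applications to Fourier algebras

The Fourier algebra $A(\Gamma)$ of a countable group $\Gamma$ is the predual of the group von Neumann algebra $L(\Gamma)$. The latter is isomorphic to its opposite. It is a II$_1$ factor when $\Gamma$ is infinite and has infinite non-trivial conjugacy classes (ICC in short). Theorem 0.2 therefore reads as follows.

**Theorem 4.1.** *Let $\Gamma,\Gamma'$ be countable groups, with $\Gamma$ ICC. If $A(\Gamma)$ is isomorphic, as a Banach space, to a subspace of $A(\Gamma')$, then $L(\Gamma)\hookrightarrow_sL(\Gamma')$.*

**Corollary 4.2.**

(i) *The Banach space $A(\mathbb F_2\times\mathbb F_2)$ does not embed in $A(\mathbb F_2)$.*

(ii) *Let $\Gamma_n$ be a lattice in $Sp(n,1)/\{\pm1\}$. Then $A(\Gamma_n)$ does not embed in $A(\Gamma_{n'})$ when $n>n'\ge2$.*

(iii) *There is a continuum of countable ICC groups such that the Fourier algebra of none of them embeds in that of another.*

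**Proof.** (i) Each amplification of $L(\mathbb F_2)$ is a corner of $L(\mathbb F_2\times F)$ for some finite group $F$, and $\mathbb F_2\times F$ is hyperbolic. By Ozawa's theorem [O1], every diffuse subalgebra of such a corner has an injective relative commutant. So the corner cannot contain $L(\mathbb F_2)\bar\otimes L(\mathbb F_2)$.

(ii) The group $\Gamma_n$ is ICC, and $L(\Gamma_n)$ has Cowling–Haagerup constant $2n-1$ by [CH]. Apply Corollary 3.1 (iii).

(iii) Popa and Vaes [PV] attach to each countably infinite group $\Gamma$ a countable ICC group $H_\Gamma$, in such a way that $L(H_\Gamma)\hookrightarrow_sL(H_{\Gamma'})$ iff $\Gamma$ embeds in $\Gamma'$. Take $\Gamma=\bigoplus_{p\in S}\mathbb Z/p\mathbb Z$, where $S$ runs over a continuum of infinite sets of primes, none contained in another. Then apply Theorem 4.1. ∎

## References

[AJP] R. Araiza, M. Junge and C. Palazuelos. On a question of Blecher, Pisier, Shlyakhtenko. arXiv:2406.05302.

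[C] A. Connes. Classification of injective factors. Ann. of Math. 104 (1976) 73–115.

[CH] M. Cowling and U. Haagerup. Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one. Invent. Math. 96 (1989) 507–549.

[CS] E. Christensen and A. Sinclair. On von Neumann algebras which are complemented subspaces of $B(H)$. J. Funct. Anal. 122 (1994) 91–102.

[DP] S. Das and J. Peterson. Poisson boundaries of II$_1$ factors. Compositio Math. 158 (2022) 1746–1776.

[ES] P. Enflo and T. Starbird. Subspaces of $L^1$ containing $L^1$. Studia Math. 65 (1979) 203–225.

[G] A. Grothendieck. Résumé de la théorie métrique des produits tensoriels topologiques. Bol. Soc. Mat. São Paulo 8 (1956) 1–79.

[H] U. Haagerup. The Grothendieck inequality for bilinear forms on $C^*$-algebras. Adv. in Math. 56 (1985) 93–116.

[HM1] U. Haagerup and M. Musat. The Effros–Ruan conjecture for bilinear forms on $C^*$-algebras. Invent. Math. 174 (2008) 139–163.

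[HM2] U. Haagerup and M. Musat. Classification of hyperfinite factors up to completely bounded isomorphism of their preduals. J. Reine Angew. Math. 630 (2009) 141–176.

[HP] U. Haagerup and G. Pisier. Bounded linear operators between $C^*$-algebras. Duke Math. J. 71 (1993) 889–925.

[HRS] U. Haagerup, H. Rosenthal and F. Sukochev. Banach embedding properties of non-commutative $L^p$-spaces. Mem. Amer. Math. Soc. 163 (2003), no. 776.

[HX] J. Huang and R. Xu. Approximation properties and local matrix structure in noncommutative $L_p$-spaces. arXiv:2611.40930.

[Kad] R. Kadison. Isometries of operator algebras. Ann. of Math. 54 (1951) 325–338.

[Kal] N. Kalton. The endomorphisms of $L_p$ $(0\le p\le1)$. Indiana Univ. Math. J. 27 (1978) 353–381.

[KV] V. Kaimanovich and A. Vershik. Random walks on discrete groups: boundary and entropy. Ann. Probab. 11 (1983) 457–490.

[LPP] F. Lust-Piquard and G. Pisier. Non-commutative Khintchine and Paley inequalities. Ark. Mat. 29 (1991) 241–260.

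[O1] N. Ozawa. Solid von Neumann algebras. Acta Math. 192 (2004) 111–117.

[O2] N. Ozawa. There is no separable universal II$_1$-factor. Proc. Amer. Math. Soc. 132 (2004) 487–490.

[OA] OpenAI. Preprint on the Kadison–Ringrose cohomology conjecture, 2026. (Quoted from memory, for attribution only.)

[P1] G. Pisier. Grothendieck's theorem for non-commutative $C^*$-algebras, with an appendix on Grothendieck's constants. J. Funct. Anal. 29 (1978) 397–415.

[P2] G. Pisier. Projections from a von Neumann algebra onto a subalgebra. Bull. Soc. Math. France 123 (1995) 139–153.

[Po1] S. Popa. Free-independent sequences in type II$_1$ factors and related von Neumann algebras. Astérisque 232 (1995) 187–202.

[Po2] S. Popa. Strong rigidity of II$_1$ factors arising from malleable actions of w-rigid groups, I. Invent. Math. 165 (2006) 369–408.

[PS] G. Pisier and D. Shlyakhtenko. Grothendieck's theorem for operator spaces. Invent. Math. 150 (2002) 185–217.

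[PV] S. Popa and S. Vaes. W$^*$-rigidity paradigms for embeddings of II$_1$ factors. Comm. Math. Phys. 395 (2022) 907–961.

[VDN] D. Voiculescu, K. Dykema and A. Nica. Free random variables. CRM Monograph Series 1, Amer. Math. Soc., 1992.

[Y] F. Yeadon. Isometries of non-commutative $L^p$-spaces. Math. Proc. Cambridge Philos. Soc. 90 (1981) 41–50.
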